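# Quantum $\mathcal R$-matrices as optimal universal gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the approximation of quantum gates by products of quantum $\mathcal R$-matrices. We construct a randomized algorithm which reaches accuracy $\epsilon$ with $O(\log(1/\epsilon))$ crossings. This length is optimal. The expected running time is polynomial in $\log(1/\epsilon)$, and the proof uses no number-theoretic conjecture. For one qubit on four strands the algorithm applies to eleven levels of the $SU(2)$ Chern-Simons theory, including the Fibonacci level, and to four levels of the $SU(3)$ theory. With more strands it applies to multi-qubit gates of $SU(2)_k$ for more than half of all levels $k$.

## 1. Introduction

A program for a topological quantum computer is a braid of anyons, and each crossing acts by a quantum $\mathcal R$-matrix. One therefore wants a short braid which approximates a given gate, and a fast way to find it.

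Kolganov and Morozov [1] studied this problem for one qubit, using the $\mathcal R$-matrices of two-bridge knots. They take an initial approximation from knot tables and refine it by the Solovay-Kitaev algorithm [2], which needs $O(\log^{3.97}(1/\epsilon))$ crossings. Larger matrices were left open there. Kuperberg [3] later lowered the exponent to any number above $1.4404\ldots$ in every dimension, and Yehuda [4] to any number above $1.1374\ldots$ for one qubit.

Braids of length $O(\log(1/\epsilon))$ exist by the spectral gap theorem [5], but this gives no efficient way to find them. For Fibonacci anyons, Kliuchnikov, Bocharov and Svore [6] gave an algorithm with this length for one- and two-qubit gates. Its polynomial running time rests on an unproved conjecture about primes. The algorithms [7] for other gate sets use similar hypotheses.

Here we reach the optimal length unconditionally, and for infinitely many levels. The algorithms [6,7] prescribe a matrix entry and then solve a norm equation. We prescribe only the trace. This leads to a quadratic equation in three variables, for which known theorems on primes suffice. The axis of the resulting rotation is out of our control, but a fixed product of commutators removes the dependence on it. For larger matrices we show that it is enough to have this construction on a single plane in the state space.

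## 2. Braids and quantum $\mathcal R$-matrices

For the $SU(N)$ theory at level $k$ we put
$$h=N+k,\qquad q=e^{i\pi/h},\qquad A=q^N,\qquad [a]_q=\frac{q^a-q^{-a}}{q-q^{-1}} .$$
Overall phases are irrelevant, so we normalize gates to determinant 1 when needed. The *ratio* of a $2\times2$ unitary matrix is the ratio of its eigenvalues, defined up to inversion.

The matrices of [1] which we need are $T\propto\mathrm{diag}(q,-q^{-1})$, $\bar T=\mathrm{diag}(1,-A)$ and
$$S=\frac1{\sqrt{[2]_q[N]_q}}\begin{pmatrix}\sqrt{[N-1]_q}&\sqrt{[N+1]_q}\\ \sqrt{[N+1]_q}&-\sqrt{[N-1]_q}\end{pmatrix}.$$
For $N>2$ the *two-bridge gates* are $T$ and $S\bar T^2S$. They preserve the orientations of the four strands, so they can be multiplied in any order. For $N=2$ orientations play no role, and the two-bridge gates are $\mathcal R_1\propto T$ and $\mathcal R_2\propto STS$. They represent the generators $\sigma_1,\sigma_2$ of the braid group $B_3$.

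For $N=2$ and even $n$, let $V_n$ be the space of $n$ fundamental strands with trivial total charge. The group $B_n$ acts on it by unitary matrices $\mathcal R_1,\dots,\mathcal R_{n-1}$. We use three known facts.

**Fusion.** The symmetric representation $[c]$ occurs in $[a]\otimes[b]$, once, when $a+b+c$ is even and $|a-b|\le c\le\min(a+b,\,2k-a-b)$. Up to factors independent of $c$, a full turn of the two strands acts on this channel by $q^{c(c+2)/2}$, and for $a=b$ a half-turn acts by $(-1)^{c/2}q^{c(c+2)/4}$.

**Rationality** [8]. In a rescaled fusion basis of $V_n$ (the seminormal basis), the Gram matrix and the $\mathcal R_i$, normalized to eigenvalues $q^2,-1$, have entries in $\mathbb Q(q^2)$.

**Density** [9]. For $h\ge5$, $h\ne6$ and $n\ge6$, the $\mathcal R_i$ generate a dense subgroup of $SU(V_n)$.

## 3. Universal quantum gates and optimal approximations

Consider a finite set of gates in $SU(d)$ with algebraic entries, together with their inverses. An *optimal compiler* is a randomized algorithm which, given $U\in SU(d)$ and $0<\epsilon<1/2$, returns a word of length $O(\log(1/\epsilon))$ within operator distance $\epsilon$ of $U$. The length and the accuracy are guaranteed on every run. The expected running time is polynomial in $\log(1/\epsilon)$.

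Implied constants depend only on the gate set. Real numbers, including the entries of $U$, are handled with $O(\log(1/\epsilon))$ digits, and rounding errors are absorbed in the error terms.

The order of the length cannot be improved. Indeed, there are $e^{O(\ell)}$ words of length at most $\ell$, and a ball of radius $\epsilon$ has volume $O(\epsilon^{d^2-1})$.

**Theorem 1.** The two-bridge gates have an optimal compiler for $SU(2)_k$ with
$$k=3,5,6,7,10,12,13,14,16,20,22,$$
and for $SU(3)_k$ with $k=5,6,7,9$.

**Theorem 2.** Let $N=2$ and $k+2=p\,h_0$, where $p$ is a positive integer and $h_0\in\{5,7,8,9,12,22\}$. Let $n\ge\max(6,\,6p-2)$ be even. Then the gates $\mathcal R_1,\dots,\mathcal R_{n-1}$ have an optimal compiler for $SU(V_n)$.

The levels in Theorem 2 have density $53/105$. The target is any unitary on $V_n$, so the theorem includes entangling gates on encoded qubits, with leakage at most $\epsilon$.

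Both proofs use two general lemmas. The first reduces the problem to small rotations in one direction.

**Lemma 1.** Let the gates generate a dense subgroup of $SU(d)$, and fix $0\ne Z\in su(d)$. Suppose that, for small $\delta$ and real $|x|\le\delta$, a procedure $\mathrm{Step}(x,\delta)$ returns a word of length $O(\log(1/\delta))$ with value
$$e^{xZ}+O(\delta^{3/2}),\tag{1}$$
in expected time polynomial in $\log(1/\delta)$. Then there is an optimal compiler.

*Proof.* By density, there are fixed words $\gamma_a$ such that the matrices $Z_a=\gamma_aZ\gamma_a^{-1}$ form a basis of $su(d)$. Fix a large constant $C$, a small $\delta_0$ and a finite $\delta_0$-net of words.

> **Algorithm** Compile$(U,\epsilon)$
>
> 1. Put $\delta\gets\delta_0$, and let $\tilde U$ be a word of the net within $\delta_0$ of $U$.
> 2. While $\delta>\epsilon$:
>    - write $U\tilde U^{-1}=\exp\sum_a x_aZ_a$ with $|x_a|\le C\delta$;
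>    - put $\tilde U\gets\big(\prod_a\gamma_a\,\mathrm{Step}(x_a,C\delta)\,\gamma_a^{-1}\big)\tilde U$;
>    - put $\delta\gets\delta^{4/3}$.
> 3. Return $\tilde U$.

One pass turns an error at most $\delta$ into an error $O(\delta^{3/2})$, which is at most $\delta^{4/3}$ for small $\delta_0$. The values of $\log(1/\delta)$ in the passes form a geometric progression bounded by $\log(1/\epsilon)$. Their sum is at most $4\log(1/\epsilon)$. ∎

The second lemma shows that fixed words can apply linear maps to a small rotation.

**Lemma 2.** Let $\Gamma\subset SU(d)$ be dense and let $K\subset\mathbb R$ be a number field. Let $\mathfrak g\subset su(d)$ be a $\Gamma$-invariant $K$-subspace with $\mathfrak g\otimes_K\mathbb R=su(d)$. Suppose that the numbers $\mathrm{tr}\,\mathrm{Ad}\,\gamma$, $\gamma\in\Gamma$, generate $K$. Then for every $K$-linear map $E:\mathfrak g\to\mathfrak g$ there are an integer $\nu\ge1$ and a word $P(s)=\prod_a\gamma_as^{n_a}\gamma_a^{-1}$, with $\gamma_a\in\Gamma$, such that
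$$P(e^X)=\exp\big(\nu EX+O(\|X\|^2)\big)$$
for all small $X\in su(d)$.

*Proof.* The representation $\mathfrak g\otimes_{\mathbb Q}\mathbb C$ is a direct sum over the embeddings of $K$. The summands are Galois conjugates of the adjoint representation, so they are irreducible. They have different characters, because the traces generate $K$.

By the Burnside density theorem, the span of $\mathrm{Ad}\,\Gamma$ has dimension $[K:\mathbb Q](d^2-1)^2$. Hence its rational span is all of $\mathrm{End}_K\,\mathfrak g$, and we can write $\nu E=\sum_an_a\,\mathrm{Ad}\,\gamma_a$ with integers $n_a$. The Baker-Campbell-Hausdorff formula finishes the proof. ∎

For finitely many maps $E$ we may take a common $\nu$.

## 4. $\mathcal R$-matrices as arithmetic gates

We regard $SU(2)$ as the group of unit quaternions. Call a subgroup $\Lambda\subset SU(2)$ *arithmetic* if:

- its traces generate a totally real number field $K$;
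- its $K$-span $B$ is a quaternion algebra which is split at exactly one real place $\tau_0$ of $K$;
- it has finite index in the group $\mathcal O^1$ of norm-one elements of an order $\mathcal O\subset B$.

The following properties are standard [10]. The algebra $B$ lies in the Hamilton quaternions, so it is a division algebra. Therefore $\tau_0$ embeds $\Lambda$ as a cocompact discrete subgroup of $SL_2(\mathbb R)$. In particular, $\Lambda$ is not virtually abelian, so it is dense in $SU(2)$. The squares of the traces of $\Lambda$ also generate $K$. Subgroups of finite index in $\Lambda$ are arithmetic.

**Theorem 3.** If gates in $SU(2)$ generate a group which contains an arithmetic subgroup, then they have an optimal compiler.

We prove this in Sections 5 and 6. First we derive Theorem 1 from it. The relation between $B_3$ at roots of unity and triangle groups, which we use for this, is well known; see for example [11].

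Takeuchi [12] listed all arithmetic Fuchsian triangle groups. For each of them, the subgroup generated by squares has finite index in the norm-one group of a quaternion order. The algebra is defined over a totally real field and is split at one real place. His list contains $(2,8,8)$, $(2,5,10)$, $(2,4,12)$ and $(2,3,m)$ for
$$m=7,8,9,10,11,12,14,16,18,24,30.\tag{2}$$

**Lemma 3.** Let $G_1,G_2\in SU(2)$ satisfy $\mathrm{tr}\,G_1G_2=0$. Suppose that a field automorphism $\tau$ of $\mathbb C$ takes their ratios to $e^{\pm2\pi i/m}$ and $e^{\pm2\pi i/l}$, where $(2,l,m)$ is one of the triples above, in any order. Then $\langle G_1,G_2\rangle$ has an arithmetic subgroup of finite index.

*Proof.* The group contains $(G_1G_2)^2=-1$, so we may change the signs of $G_1,G_2$. Then $\tau(G_1)$, $\tau(G_2)$ and their product have traces $2\cos\frac\pi m$, $2\cos\frac\pi l$ and $0$. The standard generators of the triangle group in $SL_2(\mathbb R)$ have the same traces. These three traces determine an irreducible pair up to conjugation in $SL_2(\mathbb C)$. Hence the subgroup of $\langle G_1,G_2\rangle$ generated by squares is arithmetic, with $\tau_0=\tau|_K$. ∎

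*Proof of Theorem 1.* For $N=2$ take $G_1=\mathcal R_1$ and $G_2=\mathcal R_2\mathcal R_1$. Both $G_2^3$ and $(G_1G_2)^2$ represent the full twist, which is scalar. Neither $G_2$ nor $G_1G_2$ is scalar, since $\mathcal R_1$ and $\mathcal R_2$ do not commute. So $l=3$ and $\mathrm{tr}\,G_1G_2=0$. The ratio of $G_1$ is $-q^2$. At the listed levels its order is, respectively,
$$m=10,14,8,18,12,7,30,16,9,11,24,$$
and some automorphism takes it to $e^{2\pi i/m}$.

For $N=3$ take $G_1=T^{-1}$ and $G_2=S\bar T^2S$. The diagonal entries of $G_2$ are proportional to $q(A^3-A^{-1})$ and $q^{-1}(A^3-A^{-1})$, so $\mathrm{tr}\,G_1G_2=0$. The ratios are $-\zeta$ and $\zeta^3$, where $\zeta=e^{2\pi i/h}$. For $h=8,9$ the automorphism $\zeta\mapsto\zeta^5$ gives the triples $(2,8,8)$ and $(2,3,18)$. For $h=10,12$ the automorphism $\zeta\mapsto\zeta^7$ gives $(2,5,10)$ and $(2,4,12)$.

In all cases Lemma 3 and Theorem 3 apply. ∎

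For $N=2$ only the order of $-q^2$ matters. The paper [1] uses the normalization $q=e^{2\pi i/h}$. In that normalization its Hadamard example ($k=13$) has $m=30$ and is covered. Its $\pi/8$ example ($k=9$) has $m=22$ and is not.

## 5. Braids with a given trace

Let $\Lambda$ be an arithmetic subgroup of the group generated by the gates.

**Proposition.** Let $0<\alpha\le1$ and $\ell=\log(2/\alpha)$. In expected time polynomial in $\ell$ one can find a word of length $O(\ell)$ with value $e^X\in\Lambda$, where $X\in su(2)$ and
$$\alpha\le\|X\|\le\alpha+\alpha^2 .$$

The proof occupies this section. Its plan comes from Dirichlet's proof of the three-square theorem, which uses an auxiliary prime followed by reduction of a ternary form. Random auxiliary primes were used for sums of squares by Rabin and Shallit [13].

Let $\tau_0,\tau_1,\dots,\tau_{g-1}$ be the embeddings of $K$, where $\tau_1$ is the inclusion. Write $\mathcal O_K$ for the ring of integers, $\mathrm{Nm}$ for the norm, and $|a|_\infty=\max_j|\tau_ja|$. The symbol $(a,b)$ denotes the quaternion algebra with $\mathbf i^2=a$, $\mathbf j^2=b$, $\mathbf{ij}=-\mathbf{ji}$.

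Fix a noncentral element of $\Lambda$. Let $t_0$ be its trace and put $\Delta_0=t_0^2-4$. Then $B\cong(\Delta_0,c_0)$ for some nonzero $c_0\in\mathcal O_K$. Put
$$M=8\,|\mathrm{Nm}(\Delta_0c_0)| .$$
In Step 5 we specify a positive integer $e_1$ which depends only on these fixed data. The interval
$$I=\{2\cos\varphi:\ \alpha\le e_1\varphi\le\alpha+\alpha^2\}\subset(-2,2)$$
has length $|I|\gg\alpha^3$.

### Step 1. Two candidate traces

In any coset $a+\mu\mathcal O_K$, with $0\neq\mu\in\mathcal O_K$, one can efficiently find $t$ such that
$$t\in I,\qquad \tau_0t>2,\qquad |\tau_jt|<2\ \ (j\ge2),\tag{3}$$
and $\log|t|_\infty=O(\ell+\log|\mu|_\infty)$.

Indeed, by Dirichlet's unit theorem there is a fixed unit $\eta$ with $|\tau_j\eta|<1$ for all $j\ge1$. Let $\omega_i$ be an integral basis. Choose an integer $f=O(\ell+\log|\mu|_\infty)$ such that
$$\sum_i|\tau_j(\mu\eta^f\omega_i)|<|I|/4\qquad(j\ge1),$$
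and let $\Sigma$ be the same sum for $j=0$. Take the point of $\mathbb R^g$ whose $\tau_0$-coordinate is $3+\Sigma$, whose $\tau_1$-coordinate is the midpoint of $I$, and whose other coordinates vanish. Rounding it to the coset in the basis $\mu\eta^f\omega_i$ of $\mu\mathcal O_K$ gives $t$.

First choose $t_1\equiv t_0\pmod{M\Delta_0}$. Then
$$t_1^2-4=\Delta_0D_1,\qquad D_1\equiv1\pmod M .$$
Next choose $t_2\equiv t_0\pmod{M\Delta_0}$ with $t_2\equiv0\pmod{D_1}$, and define $D_2$ in the same way. We have $\Delta_0D_2\equiv-4\pmod{D_1}$, so $D_1$ and $D_2$ are coprime. Both traces satisfy (3) and $\log|t_i|_\infty=O(\ell)$.

### Step 2. An auxiliary prime

For one of the two numbers $D\in\{D_1,D_2\}$ we now find $v\in(\mathcal O_K/D)^\times$ and a totally positive $\varpi\in\mathcal O_K$ of prime norm such that
$$\varpi\equiv1\pmod M,\qquad \varpi\equiv c_0v^2\pmod D .\tag{4}$$

We use two unconditional results. Let $\mathfrak m\ne\mathcal O_K$ be a nonzero ideal, and let $\mathrm{Cl}_{\mathfrak m}$ be the ray class group modulo $\mathfrak m$ and all real places. Characters are identified with the primitive characters inducing them. The constants $c_1,C_1>0$ depend only on $K$.

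(a) At most one character of $\mathrm{Cl}_{\mathfrak m}$ has an $L$-function with a real zero above $1-c_1/\log\mathrm{Nm}\,\mathfrak m$. This is part of the classical zero-free region; see [14].

(b) Let $\beta$ be the largest real zero of these $L$-functions, or $1/2$ if there is no larger one. For $Y\ge(\mathrm{Nm}\,\mathfrak m)^{C_1}$, every class contains at least
$$\frac{\mathrm{Li}(Y)-\mathrm{Li}(Y^\beta)}{2\,|\mathrm{Cl}_{\mathfrak m}|}-\log_2\mathrm{Nm}\,\mathfrak m$$
prime ideals of norm at most $Y$. This follows from Theorem 1.4 of Thorner and Zaman [14], applied to the ray class field. The last term removes the divisors of $\mathfrak m$.

Put $Q=|\mathrm{Nm}(MD_1D_2)|$, so that $\log Q=O(\ell)$. Fix a small $0<c_2\le c_1$ such that no character of the fixed group $\mathrm{Cl}_M$ has a real zero above $1-c_2/\log2$.

Suppose that both $\mathrm{Cl}_{MD_1}$ and $\mathrm{Cl}_{MD_2}$ had a character with a zero above $1-c_2/\log Q$. By (a) for the modulus $MD_1D_2$, these characters would coincide. The finite part of their conductor would then divide $M$, contrary to the choice of $c_2$. Hence at least one $D\in\{D_1,D_2\}$ is *good*, meaning that $\beta\le1-c_2/\log Q$ for $\mathfrak m=MD$.

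Put $H=Q^{C_2}$ and $Y=|\mathrm{Nm}\,D|\,H^g$, where $C_2$ is a large fixed integer. For a good $D$ we have $Y^\beta\le Ye^{-c_2gC_2}$. Also $|\mathrm{Cl}_{MD}|=O(Q)$. So by (b) each class contains $\gg Y/(|\mathrm{Cl}_{MD}|\log Y)$ prime ideals of norm at most $Y$.

One trial of the search goes as follows.

1. Choose $v\in\mathcal O_K/D$ uniformly.
2. Let $a(v)$ be the solution of the congruences (4) for which $a(v)/MD$ has coordinates in $[0,1)$ in the basis $\omega_i$.
3. Choose $z\in\mathcal O_K$ uniformly with coordinates in $[-C_3H,C_3H]$, where $C_3$ is a large constant.
4. Put $\varpi=a(v)+MDz$. Accept if $v$ is invertible and $\varpi$ is totally positive of prime norm.

There are $O(Y)$ pairs $(v,z)$. We count the accepted ones for a good $D$.

Let $\kappa\le Q$ be the index of the squares in $(\mathcal O_K/D)^\times$. Each square has exactly $\kappa$ square roots. The residues (4), as $v$ runs over the invertible classes, form a coset of a subgroup of index $O(\kappa)$ in $(\mathcal O_K/MD)^\times$. Taking totally positive representatives maps $(\mathcal O_K/MD)^\times$ onto a subgroup of bounded index in $\mathrm{Cl}_{MD}$. Thus these residues give $\gg|\mathrm{Cl}_{MD}|/\kappa$ classes, which contain $\gg Y/(\kappa\log Y)$ prime ideals of norm at most $Y$. We discard the $O(\sqrt Y)$ ideals of non-prime norm, which does not affect this bound.

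Each remaining ideal has a totally positive generator $\varpi$ satisfying (4) for some $v$. Multiplication by the square of a unit congruent to $1$ modulo $M$ preserves this property. Such squares have finite index in the unit group. Since $\mathrm{Nm}\,\varpi\le\prod_j(H|\tau_jD|)$, we can arrange that
$$\tau_j\varpi=O(H|\tau_jD|)\qquad\text{for all }j .$$
For large $C_3$ this generator is produced by $\kappa$ pairs $(v,z)$.

So a trial succeeds with probability $\gg1/\log Y\gg1/\ell$. We alternate trials for $D_1$ and $D_2$ until one succeeds, and therefore need not know which is good. Let $t$ be the corresponding trace, and put
$$\Delta=t^2-4=\Delta_0D,\qquad c=c_0\varpi .$$

### Step 3. A second presentation of $B$

We claim that $B'=(\Delta,c)$ is isomorphic to $B\cong(\Delta_0,c_0)$. It is enough to compare the Hilbert symbols at all places.

- At $\tau_0$ both algebras split, because $\tau_0\Delta>0$.
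- At $\tau_j$, $j\ge1$, the algebra $B$ is ramified, so $\tau_jc_0<0$. Then $\tau_jc<0$, and $\tau_j\Delta<0$ by (3). So $B'$ is ramified too.
- At a prime dividing $M$, the numbers $D$ and $\varpi$ are local squares, since they are congruent to $1$ modulo $M$ and $8\mid M$. The symbols agree.
- At all other primes $B$ splits. At a prime dividing $D$, the number $c\equiv(c_0v)^2$ is a local square, so $B'$ splits. At a prime not dividing $MD\varpi$, both $\Delta$ and $c$ are units, so $B'$ splits again.

Only the prime $\varpi$ remains. By Hilbert reciprocity the symbols agree there as well. This proves $B'\cong B$.

It also shows that $B'$ splits at $\varpi$, so $\Delta$ is a square modulo $\varpi$. We compute $\rho$ with $\rho^2\equiv\Delta\pmod\varpi$ by the usual randomized algorithm for square roots in a prime field.

### Step 4. Lattice reduction

We now find a traceless $y\in B$ with $y^2=\Delta$ and with a bounded denominator.

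Let $\mathcal L\subset B'$ be the $\mathcal O_K$-module of elements
$$w=\frac{z_1\,\mathbf{ij}+\Delta z_2\,\mathbf j+cz_3\,\mathbf i}{\varpi D},$$
where $z_1,z_2,z_3\in\mathcal O_K$ satisfy
$$z_1\equiv\rho z_2\pmod\varpi,\qquad z_1\equiv c_0vz_3\pmod D .$$
These congruences give
$$w^2=-\Delta_0c_0\,\frac{z_1^2-\Delta z_2^2-cz_3^2}{\varpi D}\in\mathcal O_K .$$
Hence $ww'+w'w\in\mathcal O_K$ for all $w,w'\in\mathcal L$. The choice $(z_1,z_2,z_3)=(0,0,D)$ shows that $c_0\mathbf i\in\mathcal L$.

For $w=x_1\mathbf i+x_2\mathbf j+x_3\mathbf{ij}$ define a Euclidean norm by
$$|w|^2=\sum_j\Big(|\tau_j(\Delta x_1^2)|+|\tau_j(cx_2^2)|+|\tau_j(\Delta cx_3^2)|\Big).$$
Then $|\tau_j(ww'+w'w)|\le2|w|\,|w'|$ for every $j$. If $0\ne w\in\mathcal L$, then $w^2$ is a nonzero algebraic integer, because $B'$ is a division algebra. So $|w|\ge1$.

At the place $\tau_j$, the three scale factors of $z_1,z_2,z_3$ have product
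$$\frac{|\tau_j(\Delta c)|^2}{|\tau_j(\varpi D)|^3}=\frac{|\tau_j(\Delta_0c_0)|^2}{|\tau_j(\varpi D)|}.$$
The congruences define a sublattice of index $|\mathrm{Nm}(\varpi D)|$ in $\mathcal O_K^3$. Therefore the covolume of $\mathcal L$ equals
$$(\mathrm{disc}\,K)^{3/2}\,\mathrm{Nm}(\Delta_0c_0)^2,$$
which does not depend on $t$ or $\varpi$.

Apply the LLL algorithm [15] to a rational quadratic form within a factor 2 of $|w|^2$. In polynomial time it returns a $\mathbb Z$-basis of $\mathcal L$ whose lengths have bounded product. Each length is at least 1, so each is bounded. Choose three basis vectors $w_1,w_2,w_3$ which are independent over $K$. The numbers
$$G_{ab}=w_aw_b+w_bw_a$$
are algebraic integers with bounded conjugates. So the nondegenerate matrix $G$ belongs to a finite set which depends only on $K,\Delta_0,c_0$.

Since $B'\cong B$, there are traceless $\hat w_1,\hat w_2,\hat w_3\in B$ with the same matrix $G$. We take the first such triple in a fixed enumeration of $B^3$. Only finitely many $G$ are possible, so this takes bounded time and gives one of finitely many triples.

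The $K$-linear map $w_a\mapsto\hat w_a$ preserves squares. The image of $\mathbf i$ is
$$y=\sum_{a,b}\hat w_a\,(G^{-1})_{ab}\,(\mathbf iw_b+w_b\mathbf i),\qquad y^2=\Delta .$$
The numbers $c_0(\mathbf iw_b+w_b\mathbf i)$ are algebraic integers, and their conjugates are $O(|\mathbf i|)=O(|t|_\infty)$. So, in a fixed $\mathbb Z$-basis of $\mathcal O$, the coordinates of $y$ are $O(|t|_\infty)$ and have bounded denominators.

### Step 5. From a quaternion to a word

The element $b=(t+y)/2\in B$ has trace $t$ and norm $1$. By Step 4, $M_1b\in\mathcal O$ for a fixed integer $M_1\ge1$. This integer does not depend on $I$.

Define $u_0=0$, $u_1=1$ and $u_{j+1}=tu_j-u_{j-1}$. Then
$$b^j=u_jb-u_{j-1},\qquad \begin{pmatrix}t&-1\\1&0\end{pmatrix}^j=\begin{pmatrix}u_{j+1}&-u_j\\u_j&-u_{j-1}\end{pmatrix}.$$
For $e_0=|SL_2(\mathcal O_K/M_1)|$ the second formula gives $M_1\mid u_{e_0}$. The first then gives $b^{e_0}\in\mathcal O^1$. We set
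$$e_1=e_0\cdot[\mathcal O^1:\Lambda]!$$
and obtain $\gamma=b^{e_1}\in\Lambda$. Since $t\in I$, we have $\gamma=e^X$ with $\alpha\le\|X\|\le\alpha+\alpha^2$. The coordinates of $\gamma$ are $e^{O(\ell)}$.

It remains to write $\gamma$ as a word. Let $\Lambda$ act on the hyperbolic plane through $\tau_0$, and fix a point $o$. The distance $\mathrm{dist}(o,\gamma o)$ equals $2\log\|\tau_0\gamma\|+O(1)$, so it is $O(\ell)$. By cocompactness every point lies within a fixed distance $R$ of the orbit $\Lambda o$. The set
$$\mathcal F=\{f\in\Lambda:\ \mathrm{dist}(o,fo)\le2R+2\}$$
is finite, and we store a word for each of its elements.

If $\gamma\notin\mathcal F$, take the point at distance $R+2$ from $o$ on the geodesic to $\gamma o$. Some $fo$ lies within $R$ of it. Then $f\in\mathcal F$ and
$$\mathrm{dist}(o,f^{-1}\gamma o)\le\mathrm{dist}(o,\gamma o)-2 .$$
By trying all of $\mathcal F$ we find an element which lowers the distance by at least 1. Repeating this $O(\ell)$ times, with exact multiplication in $\mathcal O$, writes $\gamma$ as a word of length $O(\ell)$. This proves the Proposition. ∎

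## 6. One-qubit gates through $\mathcal R$-matrices

The Proposition controls $\|X\|$ but not the direction of $X$. We now construct a fixed word whose value depends, in the leading order, only on $\|X\|$.

*Proof of Theorem 3.* Let $\mathfrak g$ be the traceless part of $B$. We have $\mathrm{tr}\,\mathrm{Ad}\,\gamma=(\mathrm{tr}\,\gamma)^2-1$, so Lemma 2 applies to $\Lambda$ and $\mathfrak g$.

The scalar product $\langle X,X'\rangle=-\frac12\mathrm{tr}\,XX'$ takes values in $K$ on $\mathfrak g$. Choose an orthogonal $K$-basis $\xi_1,\xi_2,\xi_3$ of $\mathfrak g$, and put
$$E_aX=\frac{\langle\xi_a,X\rangle}{\langle\xi_a,\xi_a\rangle}\,\xi_1,\qquad E'_aX=\langle\xi_a,X\rangle\,\xi_2 .$$
For every $X\in su(2)$ we have
$$\sum_{a=1}^3[E_aX,E'_aX]=\|X\|^2\,[\xi_1,\xi_2].$$
Let $P_a,P'_a$ be the words given by Lemma 2, with a common $\nu$. Define
$$F(s)=\prod_{a=1}^3P_a(s)\,P'_a(s)\,P_a(s)^{-1}P'_a(s)^{-1}.$$
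Then
$$F(e^X)=\exp\big(\|X\|^2Z+O(\|X\|^3)\big),\qquad Z=\nu^2[\xi_1,\xi_2]\ne0 .\tag{5}$$

We can now define $\mathrm{Step}(x,\delta)$. If $|x|<\delta^2$, return the empty word. Otherwise apply the Proposition with $\alpha=\sqrt{|x|}$. It gives a word $s=e^X$ of length $O(\log(1/\delta))$ with
$$\|X\|^2=|x|+O(|x|^{3/2}).$$
Return $F(s)$ if $x>0$ and $F(s)^{-1}$ if $x<0$. By (5) this word satisfies (1), and Lemma 1 applies. ∎

This also completes the proof of Theorem 1.

## 7. Multi-qubit gates through $\mathcal R$-matrices

We now assume the hypotheses of Theorem 2. At most of these levels the order of $-q^2$ is not in the list (2). We find an arithmetic group on a different plane, by braiding cables of strands. Cables have been used to construct entangling gates in [16].

Put $K=\mathbb Q(\cos\frac{2\pi}h)$. Let $\mathfrak g\subset su(V_n)$ consist of the operators whose entries in the seminormal basis lie in $\mathbb Q(q^2)$. It is a braid-invariant $K$-form of $su(V_n)$. If $a,b\ge1$ are the multiplicities of the two eigenvalues of $\mathcal R_1$, then
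$$\mathrm{tr}\,\mathrm{Ad}\,\mathcal R_1=a^2+b^2-1-2ab\cos\frac{2\pi}h .$$
This number generates $K$, so Lemma 2 applies.

**Lemma 4.** There are a plane $W\subset V_n$, defined over $\mathbb Q(q^2)$, and two braids $\mathcal C_1,\mathcal C_2$ preserving it, whose normalized restrictions have an optimal compiler for $SU(W)$.

*Proof.* Put $r=2p-1$. Divide the first $2r+1$ strands into two cables of $r$ strands and one single strand. Define $W$ by the following conditions:

- each cable has charge $[r]$;
- the first $2r+1$ strands have total charge $[r]$;
- the rest of the fusion path is a fixed path from $[r]$ to the trivial charge.

Such a path exists because $n$ is even and $n\ge3r+1$. The first condition says that all $\mathcal R_i$ inside the cables act by the eigenvalue of the symmetric channel. The other two are coordinate conditions. So $W$ is defined over $\mathbb Q(q^2)$, and
$$W\cong\mathrm{Hom}\big([r],\,[r]\otimes[r]\otimes[1]\big).$$
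Since $r$ is odd and $3r+1\le2k$, this space is two-dimensional. For either neighbouring pair the intermediate channels are $[r-1]$ and $[r+1]$.

Let $\mathcal C_1$ exchange the two cables, and let $\mathcal C_2$ take the single strand once around the adjacent cable. These are the cablings of $\sigma_1$ and $\sigma_2^2$, and they preserve $W$. By Section 2 their ratios on $W$ are
$$-q^{r+1}=-q_0^2,\qquad q^{2r+2}=q_0^4,\qquad\text{where }q_0=q^p=e^{i\pi/h_0}.$$
The braid $(\sigma_1\sigma_2^2)^2$ is the full twist, so $(\mathcal C_1\mathcal C_2)^2$ is scalar on $W$. The product $\mathcal C_1\mathcal C_2$ is not scalar, because $-q_0^2\ne q_0^{\pm4}$. Hence it is traceless on $W$.

The same holds for the two-bridge gates $\mathcal R_1,\mathcal R_2^2$ at level $h_0-2$. After normalization the two pairs have the same three traces, so they are conjugate in $SU(2)$. The level $h_0-2$ occurs in Theorem 1, and $\langle\sigma_1,\sigma_2^2\rangle$ has index 3 in $B_3$. So the group generated on $W$ contains an arithmetic subgroup, and Theorem 3 applies. ∎

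We have no control over the action of these braids outside $W$. We will therefore use them only to conjugate a small rotation which is almost supported on $W$.

The next lemma supplies a small rotation. It uses fixed-point sequences, which were introduced by Grover and applied to anyons by Reichardt [17].

**Lemma 5.** For small $\delta$ one can find, in time polynomial in $\log(1/\delta)$, a braid of length $O(\log(1/\delta))$ whose value on $V_n$ is $e^X$, with $X\in su(V_n)$ and
$$\delta^{4/5}\le\|X\|\le\delta^{3/4}.$$

*Proof.* Consider the group generated by $J=\mathcal R_2\mathcal R_1^2\mathcal R_2$ and $\mathcal R_3$. It preserves the charge $[a]$ of the first two strands and the charge $[c]$ of the first four. So $V_n$ splits into copies of the spaces $\mathrm{Hom}([c],[a]\otimes[1]\otimes[1])$. These have dimension at most one, except for the two-dimensional block with $a=c=2$. That block occurs because $n\ge6$.

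On this block $J$ has ratio $q^6$ and $\mathcal R_3$ has ratio $-q^2$. In the eigenbasis of $J$, the off-diagonal entry of $\mathcal R_3$ has modulus $\sqrt{[2]_q[4]_q}/[3]_q\ne0$. Thus they are rotations about different axes. At our levels both have order at least 3, and one has even order at least 6. It is $J$ if $h\equiv2\pmod4$, and $\mathcal R_3$ otherwise. No proper closed subgroup of $SO(3)$ contains such a pair, so the group is projectively dense on the block.

Some power $\Theta$ of the generator of even order is proportional to $\mathrm{diag}(1,e^{i\pi/L})$ in its eigenbasis, where $L=2$ or $L\ge3$ is odd. For a unitary $U$ on the block put
$$\mu(U)=|U_{12}|\quad(L\text{ odd}),\qquad \mu(U)=\big||U_{11}|^2-|U_{12}|^2\big|\quad(L=2).$$
There is a word $\Phi(U)$, made of powers of $\Theta$ and exactly $L$ letters $U^{\pm1}$, such that
$$\mu(\Phi(U))=\mu(U)^L .\tag{6}$$

For $L=2$ take $\Phi(U)=U\Theta U^{-1}$. Then
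$$|\Phi(U)_{12}|^2=2|U_{11}|^2|U_{12}|^2=\tfrac12\big(1-\mu(U)^2\big),$$
which gives (6).

For odd $L$ we use the sequence of Yoder, Low and Chuang [18] with error parameter zero. It consists of $U$ followed by $(L-1)/2$ factors
$$U\,\mathrm{diag}(e^{-i\alpha_j},1)\,U^{-1}\,\mathrm{diag}(e^{i\beta_j},1),\qquad \alpha_j=-\beta_{(L+1)/2-j}=\pi-\frac{4\pi j}L,$$
applied in the order $j=1,2,\dots$. It turns the failure probability $|U_{12}|^2$ into $|U_{12}|^{2L}$. All its phases are multiples of $\pi/L$, so its diagonal factors are proportional to powers of $\Theta$. This gives (6).

For odd $L$ put $s(U)=U\Theta U^{-1}\Theta^{-1}$. For $L=2$ put $s(U)=(U\Theta^2U^{-1}\Theta^{-2})^4$; here the commutator has trace $\pm2\mu$ on the block, where $\mu=\mu(U)$. Commutators act trivially on the one-dimensional blocks. So on the whole of $V_n$ we have
$$\|s(U)-1\|=|1-e^{i\pi/L}|\,\mu\qquad\text{or}\qquad\|s(U)-1\|=4\mu\sqrt{1-\mu^2},$$
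respectively.

By density, fix finitely many words $U$ such that every number in $[1,L]$ is within a factor $1.01$ of some $\log(1/\mu(U))$. Given $\delta$, choose one of them and an integer $j$ such that $L^j\log(1/\mu(U))$ is within a factor $1.01$ of $0.77\log(1/\delta)$. The braid $s(\Phi^j(U))$ has length $O(L^j)=O(\log(1/\delta))$. By (6) it has the required size for small $\delta$. ∎

*Proof of Theorem 2.* The plane $W$ is defined over $\mathbb Q(q^2)$. So there is a nonzero $Z\in\mathfrak g$ which preserves $W$ and vanishes on $W^\perp$. Let $f_a$ be a basis of the $K$-linear functionals on $\mathfrak g$. Let $P_a$ be the words given by Lemma 2 for the maps $X\mapsto f_a(X)Z$, with a common $\nu$.

We construct $\mathrm{Step}(x,\delta)$. Take $s=e^X$ from Lemma 5, and choose $a$ for which $|f_a(X)|$ is at least half of the largest such value. Put $\lambda=\nu f_a(X)$ and $u=P_a(s)$. Then
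$$u=e^{\lambda Z}+O(\delta^{3/2}),\qquad \delta^{4/5}\ll|\lambda|\ll\delta^{3/4}.$$

We aim two conjugates of $u$, following Kuperberg [3]. For small $\delta$ we have $|x/\lambda|\le1$. In $su(W)\cong\mathbb R^3$ there are two vectors $Z_\pm$, of the same length as $Z$, with
$$Z_++Z_-=\frac x\lambda\,Z .$$
By Lemma 4 we find braids $\gamma_\pm\in\langle\mathcal C_1,\mathcal C_2\rangle$ of length $O(\log(1/\delta))$ such that
$$\gamma_\pm Z\gamma_\pm^{-1}=Z_\pm+O(\delta).$$
This holds on all of $V_n$, because $\gamma_\pm$ preserve $W^\perp$ and $Z$ vanishes there. Conjugation does not enlarge the error in $u$, and $\lambda^2=O(\delta^{3/2})$. Therefore
$$\gamma_+u\gamma_+^{-1}\,\gamma_-u\gamma_-^{-1}=e^{\lambda Z_+}e^{\lambda Z_-}+O(\delta^{3/2})=e^{xZ}+O(\delta^{3/2}).$$
This braid has length $O(\log(1/\delta))$, and Lemma 1 applies. ∎

## 8. Conclusion

We have shown that products of quantum $\mathcal R$-matrices of the optimal length $O(\log(1/\epsilon))$ can be found in expected polynomial time, with no unproved hypothesis. For Fibonacci anyons this removes the need for the conjecture used in [6]. At the other levels of Theorems 1 and 2 it improves on the exponents of [1,3,4]. Theorem 2 also covers entangling gates at an infinite set of levels.

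The constants depend on the level and on the number of strands. We have not estimated them, and we do not claim an advantage at practical accuracies. The method also needs an arithmetic group acting on some plane. We have not constructed one at the remaining levels, for example when $k+2$ is a prime greater than 7, so the theorems say nothing about those levels.
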